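\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bd}{\partial}

\begin{document}
\title[Tight contact structures and periodic orbits]{Tight contact structures and periodic orbits on fibered hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Honda, Kazez and Mati\'c proved that a pseudo-Anosov mapping torus carries exactly one tight contact structure in each extremal Euler class. We classify tight contact structures beyond the extremal class. Fix a pseudo-Anosov map and an integer $K$. On every sufficiently deep finite cover of the fiber, and for every lift of the map with no singular point of period at most $K$, the tight contact structures whose Euler number is $k\le K$ steps from extremal correspond bijectively to the $k$-point invariant sets of the lift. All of them are perturbations of taut foliations. The proof rests on a classification of the tight contact structures which are extremal on a surface whose complement is a book of $I$-bundles.
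\end{abstract}

\maketitle

A closed atoroidal 3-manifold carries finitely many tight contact structures up to isotopy \cite{CGH}. The finiteness theorem does not say what these structures are, or what their number measures. Among closed hyperbolic manifolds, complete lists are known for families of surgeries on the figure-eight knot and the Whitehead link \cite{CM,MN}. For those which fiber over the circle, the basic result is due to Honda, Kazez and Mati\'c \cite{HKM}: when the Euler class is extremal on the fiber, the only tight contact structure is the perturbed fibration. They took this as a sign that tight contact structures might be a discrete counterpart of foliations, and they left the other Euler classes open. We know of no later classification in those classes, although Cofer \cite{Co} treated one non-extremal boundary condition on a thickened surface of genus two.

We prove that, after passing to a cover of the fiber, the next Euler classes obey the following rule.

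\medskip\noindent
{\it Principle:} A tight contact structure whose Euler class is close to extremal is the perturbed fibration, turned over along finitely many closed orbits of the suspension flow.
\medskip

Let $f$ be a pseudo-Anosov map of a closed oriented surface $\Sigma$, with mapping torus $M_f$. The {\it defect} of a tight contact structure $\xi$ on $M_f$ is the nonnegative integer
$$\tfrac12\big(\langle e(\xi),\Sigma\rangle-\chi(\Sigma)\big).$$
Let $N_k(f)$ be the number of isotopy classes of defect $k$. The theorem of \cite{HKM} says that $N_0(f)=1$. A finite invariant set $X\subset\Sigma$ suspends to a union of closed orbits, whose homology class we denote by $[X]$.

\begin{thm}\label{main}
For every pseudo-Anosov map $f$ of $\Sigma$ and every $K\geq1$ there is a finite cover $\Sigma_0\to\Sigma$ with the following property. Let $\Sigma'\to\Sigma_0$ be any connected finite cover, and let $f'$ be any lift of $f$ to $\Sigma'$ which has no singular point of period at most $K$. Then for each $k\le K$ there is a bijection $X\mapsto\xi_X$ from the $f'$-invariant $k$-point subsets of $\Sigma'$ to the isotopy classes of tight contact structures of defect $k$ on $M_{f'}$. Moreover:
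\begin{enumerate}
\item $\xi_X$ is obtained from the perturbed fibration $\xi_\emptyset$ by a modification inside solid tori around the orbits of $X$, and $e(\xi_X)=e(\xi_\emptyset)+2PD[X]$.
\item $\xi_X$ is a $C^0$-small perturbation of a taut foliation. In particular it is universally tight and weakly symplectically fillable.
\end{enumerate}
\end{thm}

Thus $N_1(f')$ is the number of fixed points of $f'$. More generally, the count is an Euler product over the closed orbits $\gamma$, with $|\gamma|$ denoting the period:
$$\sum_k N_k(f')\,z^k\ \equiv\ \prod_\gamma\big(1+z^{|\gamma|}\big)\pmod{z^{K+1}}.$$
Different sets $X$ give different contact structures even when they are homologous.

\begin{cor}\label{virtual}
For all $K$ and $n$, every closed oriented hyperbolic 3-manifold has a finite cover $M_{f'}$ for which the conclusions of Theorem~\ref{main} hold and $f'$ has at least $n$ fixed points.
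\end{cor}

The cover depends on $K$. We make no claim about $M_f$ itself, or about defects comparable to the genus of the fiber.

The idea of the proof is that, in a deep cover, a class which is nearly extremal on the fiber is exactly extremal on another surface, and this surface meets all but finitely many orbits. We therefore need to extend the theorem of \cite{HKM} from fibers to such surfaces.

Let $S$ be a closed cooriented incompressible surface, possibly disconnected, in a closed oriented hyperbolic 3-manifold $M$. Write $M=(S\times[0,1])\cup N$, with $\bd_-N=S\times\{1\}$ and $\bd_+N=S\times\{0\}$. We call $N$ a {\it book} if $N=(P\times I)\cup V_1\cup\dots\cup V_m$, with $m\geq1$, where:
\begin{itemize}
\item The components of the surface $P$, called {\it pages}, have nonempty boundary, $P\times\{0\}\subset\bd_-N$, and $P\times\{1\}\subset\bd_+N$.
\item The {\it bindings} $V_i$ are disjoint solid tori, whose union meets $P\times I$ in $\bd P\times I$.
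\item Each $\bd V_i$ is a union of parallel annuli, $\pi_1$-injective in $M$, which lie cyclically in $\bd_-N$, $\bd P\times I$, $\bd_+N$, $\bd P\times I$, and so on.
\item A meridian of $V_i$ has intersection number $2p_i\ge4$ with the {\it sutures} $s=\bd P\times\{\frac12\}$.
\end{itemize}
Let $E$ be the exterior of the bindings in $M$. The book is {\it thick} if every connected essential surface $F\subset E$ with nonempty boundary satisfies
\begin{equation}\label{thick}
-\chi(F)\ \geq\ 10\,\#\bd F+|\bd F\cap s|.
\end{equation}

Orient the core $\gamma_i$ of $V_i$. Given a tight contact structure on $V_i$ with dividing set $s\cap V_i$, take a convex meridian disk $D$ with efficient boundary and $\gamma_i\cdot D=1$. Define $\kappa_i\in\{0,\dots,p_i-1\}$ by
$$\chi(D_+)-\chi(D_-)=2\kappa_i-(p_i-1).$$
Each of the extreme values $0$ and $p_i-1$ determines the dividing set of $D$, and hence the contact structure on $V_i$.

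\begin{thm}\label{book}
Suppose that $N$ is a thick book and that every $\gamma_i$ is nonzero in $H_1(M;\Q)$. There is a contact structure $\xi_E$ on $E$, with convex boundary and dividing set $s$, such that:
\begin{enumerate}
\item Every tight contact structure $\xi$ on $M$ with $\langle e(\xi),S\rangle=\chi(S)$ is isotopic to an extension of $\xi_E$.
\item For $X\subset\{1,\dots,m\}$, let $\xi_X$ be the extension with $\kappa_i=p_i-1$ for $i\in X$ and $\kappa_i=0$ otherwise. Each $\xi_X$ is isotopic to a $C^0$-small perturbation of a taut foliation, and no two of them are isotopic.
\end{enumerate}
In particular, if every $p_i$ equals $2$, there are exactly $2^m$ tight contact structures with $\langle e(\xi),S\rangle=\chi(S)$.
\end{thm}

The closest earlier work, apart from \cite{HKM}, concerns which Euler classes occur. Yazdi \cite{Ya} used surfaces whose complements have solid torus guts to restrict the Euler classes of taut foliations, and Sivek and Yazdi \cite{SY} built tight contact structures on his examples. Liu \cite{Li} showed by Floer theory that a weakly fillable structure of defect one requires a fixed point in the corresponding real homology class. He also used finite covers to control the faces of Fried's cone. Immersed surfaces transverse to a suspension flow were studied by Cooper, Long and Reid \cite{CLR}. In Section~\ref{sec:class} we follow Ghiggini \cite{Gh} in separating contact structures by regluing along a surface, and the foliations used there come from Gabai \cite{Ga}.

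\medskip\noindent
The following conventions are in force throughout.
\begin{enumerate}
\item Contact structures are positive and cooriented.
\item $|\alpha\cap\beta|$ is the geometric intersection number, and $\#$ counts components. A curve is {\it efficient} if it meets the dividing set minimally.
\item A boundary condition is specified by its dividing set, and we insert $I$-invariant collars whenever convenient.
\item A surface with boundary is {\it essential} if it is $\pi_1$-injective, is not a disk, and has no essential arc homotopic rel endpoints into the boundary of the ambient manifold.
\item Statements in \cite{HKM} are numbered as in the arXiv version.
\end{enumerate}

\section{Tools from convex surface theory}\label{sec:convex}

We use freely the flexibility theorem, Legendrian realization, edge-rounding, folding, the Imbalance Principle, and the uniqueness of the tight ball; see \cite{Gi,H} and \cite[\S1]{HKM}.

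Let $F$ be a closed convex surface without sphere components in a tight manifold. No component of $F_\pm$ is a disk, so
$$\langle e(\xi),F\rangle-\chi(F)=-2\chi(F_-)$$
is even and nonnegative. We call $F$ {\it extremal} if it is zero. This is a condition on each component, and it means that $F_-$ consists of annuli. We call these annuli {\it rings} and name them by their cores. A {\it layer} is a tight product $F\times I$, with $F$ connected, whose boundary is convex and extremal.

Two remarks will be used repeatedly.
\begin{itemize}
\item[(R1)] Suppose that an embedded annulus in a tight manifold has Legendrian boundary of twisting zero. Then the Euler number of $\xi$ on the annulus, relative to the tangents of the boundary, is zero. Indeed, after a perturbation all its dividing curves are closed and essential.
\item[(R2)] Suppose that a layer is $I$-invariant near a spanning arc of a ring, and that a curve $\sigma$ crosses the ring along this arc. Then $\sigma\times I$ can be made convex with a vertical dividing arc there. Consequently no $\bd$-parallel arc of $\sigma\times I$ straddles either dividing curve at this crossing.
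\end{itemize}

\begin{thm}[Honda--Kazez--Mati\'c]\label{hkm}
Consider layers of genus at least two with a single ring $\alpha$ on the bottom and a single ring $\beta$ on the top, both nonseparating.
\begin{enumerate}
\item[(a)] If $\alpha$ and $\beta$ are independent in homology, there are four such layers. They are distinguished by their relative Euler classes $\pm\alpha\pm\beta$. Relative Euler classes add under stacking.
\item[(b)] If $|\alpha\cap\beta|=1$, exactly two of the four are obtained by attaching one bypass. They are called {\em basic slices} for $(\alpha,\beta)$.
\item[(c)] A basic slice for $(\alpha,\beta)$ contains one for $(\alpha',\beta)$ whenever $|\alpha'\cap\alpha|=0$ and $|\alpha'\cap\beta|=1$, and likewise in the second entry. It also contains disjoint copies of both basic slices for $(\alpha,\beta)$.
\item[(d)] If $\alpha=\beta$, and the annulus over some curve meeting $\alpha$ once has two vertical dividing arcs, then the layer is $I$-invariant.
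\end{enumerate}
\end{thm}

In \cite{HKM}, part (a) is in Theorem 0.1 and \S5.3, part (b) is in \S4.4, part (c) is the Operation of \S5.1 together with the proof of Lemma 5.4, and part (d) is in the proof of Proposition 5.3.

\begin{lemma}\label{free}
In genus at least three, every basic slice contains every other.
\end{lemma}

\begin{proof}
By Theorem~\ref{hkm}(c), it suffices to show that the moves described there connect any two ordered pairs of curves meeting once. The mapping class group is transitive on such pairs. It is generated by the twists about a chain $c_1,\dots,c_{2g}$ and a curve meeting only $c_4$. The moves connect $(c_1,c_2)$ to $(c_5,c_6)$, and each generator fixes one of these two pairs. Hence the whole group preserves their component.
\end{proof}

The next lemma is extracted from the proof of \cite[Proposition 6.2]{HKM}.

\begin{lemma}\label{bypass}
Let $F$ be a connected extremal convex surface of genus at least two in a tight manifold. Attach a bypass along a subarc of an efficient closed curve. The resulting layer contains either a basic slice, or a parallel convex surface whose rings are those of $F$ with one deleted.
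\end{lemma}

\begin{proof}
The attaching arc consists of a spanning arc of a ring $a$ and an essential arc $d\subset F_+$. There are three types.

{\bf Type A.} The arc $d$ ends on another ring. Then the bypass deletes $a$.

{\bf Type B.} The arc $d$ ends on the opposite side of $a$. Then $a$ is replaced by a ring $a'$ with $|a\cap a'|=1$, and the layer is invariant outside a one-holed torus. If $a$ is the only ring, this is a basic slice. Otherwise take an efficient curve $\sigma$ which meets $a$ once, misses $a'$, and crosses some other ring. By the Imbalance Principle and (R2), $\sigma\times I$ contains a bypass of Type A which deletes $a$.

{\bf Type C.} The arc $d$ returns to the same side of $a$. The layer is invariant outside a pair of pants $Y$, whose boundary curves are parallel to $a$, to the new ring $a'$, and to a third curve $b$. All three are essential.

The curves $a$ and $a'$ are not isotopic. Otherwise $Y$ would lie in a one-holed torus. Cutting this torus along $a$ gives a pair of pants in which our efficient curve has equally many endpoints on the two copies of $a$, and so has no arc from one copy to itself.

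If $b$ is nonseparating, some curve $\sigma$ meets one of $a,a'$ once and misses the other. By the Imbalance Principle and (R2), there is a bypass of Type A or B for that ring, on the bottom or the top of the layer.

If $b$ separates, the components of $F\setminus Y$ adjacent to $b$ and to $a$ both have positive genus. Form $\sigma$ by joining, through $Y$, a nonseparating arc in each. It meets $a$ twice and misses $a'$. The resulting bypass for $a$ is of Type A, or of Type C with nonseparating third curve. This returns us to an earlier case.

No step changes the rings other than $a$ and its successors, so the lemma follows.
\end{proof}

\begin{lemma}\label{filling}
Suppose that a layer of genus at least two contains, at successive heights, Legendrian curves $b_1,\dots,b_r$ of twisting zero which are isotopic to level curves and together fill the surface. Then it contains a basic slice.
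\end{lemma}

\begin{proof}
Start from the bottom. As long as some ring crosses $b_1$ essentially, an annulus running up to $b_1$ contains a bypass, to which Lemma~\ref{bypass} applies. Then continue with $b_2$, and so on. If no basic slice ever appeared, every ring would eventually be deleted. But a dividing set cannot be empty.
\end{proof}

\section{Tools from hyperbolic geometry}\label{sec:hyp}

In this section $M=M_f$ carries its hyperbolic metric, $\pi=\pi_1M$, and $t\in H^1(M)$ is dual to the fiber. We recall three facts about the suspension flow; see \cite{FLP}.
\begin{itemize}
\item The fibered cone of $t$ is rational and polyhedral, its closure contains no line, and it consists of the classes positive on all closed orbits.
\item A closed surface transverse to the flow is incompressible, and the Euler class $e_0$ of the fibration evaluates on it to its Euler characteristic.
\item The flow is expansive: two orbits in $\HH^3$ which stay a bounded distance apart at equal heights are equal.
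\end{itemize}
By the theorem of Agol \cite{A2}, which builds on work of Wise, $\pi$ has a finite index subgroup mapping onto the free group $F_2$, and every finitely generated subgroup of $\pi$ is separable.

\begin{lemma}\label{walls}
There is a closed immersed surface $W\to M$, transverse to the flow, which lifts to an embedding in a finite regular cover, has quasi-Fuchsian components, and satisfies $[W]=q[\Sigma]$ in rational homology for some $q>0$.
\end{lemma}

\begin{proof}
Take a finite cover whose group maps onto $F_2$, and let $g_1,\dots,g_r\in F_2$ be the images of its singular orbits. Choose a normal subgroup $F'\subset F_2$ of large index $d$, modulo which every nontrivial $g_i$ has order at least $2r$. In the corresponding cover, at most $d/2$ singular orbits have nontrivial image in $F'$, whereas $F'$ has rank $d+1$. So more than $b_1(M)$ independent rational classes vanish on all singular orbits.

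Pass to a regular cover $M_1$ of $M$, and subtract from one of these classes its average under the deck group. We obtain a rational class $v\ne0$ which vanishes on the singular orbits and whose translates sum to zero. It does not lie in the closed fibered cone, so the ray $t+\lambda v$, $\lambda\geq0$, leaves that cone at a rational point. Let $u$ be an integral multiple of this point.

The class $u$ is nonnegative on all closed orbits and positive on the singular ones. Such a class is dual to an embedded surface $W\subset M_1$ transverse to the flow. This is Mosher's transverse surface theorem \cite{Mo}, in the form given in \cite{LMT}, where positivity on the singular orbits makes a blowup unnecessary. Each component of $W$ lies on the boundary of the cone, so it is not a fiber, and is therefore quasi-Fuchsian. Finally, the translates of $u$ sum to a positive multiple of $t$.
\end{proof}

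We call the lifts to $\HH^3$ of the components of $W$ {\it walls}. The next proposition is what makes deep covers tractable.

\begin{prop}\label{deep}
For every $n$ there is a finite set $\mathcal O$ of closed orbits of $M$ such that, for every $\ell$, some finite index normal subgroup $G\subset\pi$ has the following property.

Let $M'\to M$ be a finite cover whose group $\Pi$ has abelian image in $\pi/G$. Let $\mathcal B$ be a set of at most $n$ components of the preimage $W'$ of $W$. Then the orbits of $M'$ which meet no component outside $\mathcal B$ are closed orbits lying over $\mathcal O$, and their lifts to $\HH^3$ are at mutual distance at least $\ell$. In particular, there are finitely many of them.
\end{prop}

\begin{proof}
{\bf Step 1: distant pairs of walls.} If the convex hulls of two walls are far enough apart, their stabilizers $H_1,H_2$ generate the free product $H_1*H_2$. To see this, bisect the common perpendicular of the hulls by a plane. Each half-space projects to the hull on the other side with diameter less than the systole of $M$, so ping-pong applies. Call such a pair {\it distant}.

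An orbit segment of duration $T$ crosses at least $qT-O(1)$ walls, each at most once. The walls fall into finitely many families, each made of disjoint separating planes with a uniform gap. So we may fix $T$ such that every segment of duration $T$ crosses a distant pair.

Let $\mathcal Q$ be the set of ordered distant pairs crossed by a common segment of duration $T$. The group $\pi$ acts freely on $\mathcal Q$, with a finite number $\nu$ of orbits. Choose equivariantly a point of $\HH^3$ for each pair, and choose $r$ so that every such segment lies within $r$ of the point assigned to its pair. Put $D=4\nu n^2r$.

{\bf Step 2: choice of $G$.} Let $G_0$ be a finite index normal subgroup, all of whose nontrivial elements have very large translation length. How large will depend only on $D$ and $\ell$.

For a pair in $\mathcal Q$, put $\bar H_i=H_i/(H_i\cap G_0)$. Take a finite quotient of $\bar H_1*\bar H_2$ in which the reduced words of length four remain distinct, and let $J$ be the kernel of the map from $H_1*H_2$ to this quotient. By separability there is a finite index normal subgroup $G\subset G_0$ with $G\cap(H_1*H_2)\subset J$. We choose $G$ to work for all $\nu$ orbits of pairs, and we set $\Pi_0=\Pi G_0$.

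We claim that, for $\mathbf p=(W_1,W_2)\in\mathcal Q$, the translates $g\mathbf p$ with $gW_1\in\Pi W_1$ and $gW_2\in\Pi W_2$ fall into at most two $\Pi_0$-orbits.

Modulo $\Pi$, such a translate is $h\mathbf p$ with $h\in H_1$, and $hh_2\in\Pi$ for some $h_2\in H_2$. Those with $h\in\Pi_0$ lie in the orbit of $\mathbf p$. If $h\notin\Pi_0$, then neither $h$ nor $h_2$ lies in $G_0$. Now take two such products $hh_2$ and $h'h_2'$. They commute modulo $G$, and hence modulo $J$. So the reduced words $\bar h\bar h_2\bar h'\bar h_2'$ and $\bar h'\bar h_2'\bar h\bar h_2$ are equal. This gives $h'h^{-1}\in G_0$ and proves the claim.

{\bf Step 3: periodicity.} Let $\omega\subset\HH^3$ be a lift of an orbit which meets only components in $\mathcal B$. By the claim, the pairs it crosses lie in at most $2\nu n^2$ orbits of $\Pi_0$. Its image in $\HH^3/\Pi_0$ is connected and is covered by that many balls of radius $r$, so it has diameter at most $D$.

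Fix $y\in\omega$, and let $\Lambda$ be generated by the elements of $\Pi_0$ which move $y$ by at most $2D$. Since $\omega$ is connected, it stays within $D$ of $\Lambda y$. The group $\Pi_0/G_0$ is abelian, so the commutator of two generators lies in $G_0$. It moves $y$ by at most $8D$, and is therefore trivial. Hence $\Lambda$ is infinite cyclic.

Let $g$ be one of the nontrivial generators just used. The orbit $\omega$ stays a bounded distance from $\langle g\rangle y$. So $t(g)\neq0$, and $\omega$ and $g\omega$ stay a bounded distance apart at equal heights. By expansiveness, $g\omega=\omega$. The number $|t(g)|$ is bounded by some $n_0$ depending only on $D$. Let $\mathcal O$ be the set of closed orbits of $M$ of period at most $n_0$.

Finally, suppose that two such lifts $\omega,\omega'$ come within $\ell$ of each other. The commutator of the corresponding elements $g,g'$ lies in $G_0$, and moves some point a distance bounded in terms of $n_0$ and $\ell$. So it is trivial. Then $g$ and $g'$ have a common power, and $\omega=\omega'$ by expansiveness.
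\end{proof}

\begin{lemma}\label{area}
For each finite set $\mathcal O$ of closed orbits of $M$ there is an $\ell$ with the following property. Let $\gamma_1,\dots,\gamma_m$ be closed orbits over $\mathcal O$ in a finite cover, whose lifts are at mutual distance at least $\ell$. Let $E$ be their exterior, and let $s\subset\bd E$ be cut out by their local stable and unstable leaves. Then \eqref{thick} holds.
\end{lemma}

\begin{proof}
An orbit in $\mathcal O$ and its geodesic are both cores of the same solid torus cover, so they are isotopic there by a compactly supported isotopy. For large $\ell$, we may therefore replace the $\gamma_i$ by geodesics with disjoint embedded tubes of large radius $R$.

The torus at radius $R-1$ covers one of finitely many flat tori, each of which grows like $e^R$ with convergent shape. So every essential curve $u$ on it has length at least $L(1+|u\cap s|)$, where $L\to\infty$ as $R\to\infty$.

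In a tube the metric is $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dz^2$. On $r<1$, replace $\sinh$ and $\cosh$ by fixed positive, increasing, strictly convex functions on $(-\infty,1]$ which are exponentials near $-\infty$. This gives a complete cusped metric on the interior of $E$, with curvature at most $-\epsilon$ for a universal $\epsilon>0$.

We now apply the area argument of \cite[\S5]{A1}. There is no essential annulus or M\"obius band in such a manifold. Any other essential surface $F$ can be straightened along an ideal triangulation, and then has area at most $2\pi|\chi(F)|/\epsilon$. Because $F$ is essential, for almost every $r\in[R-1,R]$ the preimage of the tori of radius $r$ contains a separate curve parallel to each component of $\bd F$. Integrating over $r$ gives
$$L\big(\#\bd F+|\bd F\cap s|\big)\le2\pi|\chi(F)|/\epsilon.$$
For large $L$ this implies \eqref{thick}.
\end{proof}

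\section{Computation on a book}\label{sec:book}

We now assume the hypotheses of Theorem~\ref{book} and prove its first part.

We may suppose that {\it each component of $N$ contains exactly one binding}. To arrange this, for $0<i<m$ add to $S$ the surface made of $P\times\{i/m\}$ and of annuli parallel to $V_j\cap\bd_+N$ for $j\le i$ and to $V_j\cap\bd_-N$ for $j>i$. Then absorb any product components of the complement into $S\times[0,1]$. Each added surface is homologous to $S$ and has the same Euler characteristic. So the extremal condition is unchanged, as are $E$ and $s$.

\subsection{Finding basic slices}

\begin{lemma}\label{imbalance}
Every page has genus at least six. If $C\subset S$ is a nonempty multicurve with essential components, then some page contains an essential simple closed curve $c$, possibly boundary-parallel, with
$$|(c\times\{0\})\cap C|\neq|(c\times\{1\})\cap C|.$$
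\end{lemma}

\begin{proof}
In the universal cover of $E$, the lifts of the components of $S\times[0,1]$ and $P\times I$ are the vertices of a tree. Each boundary plane determines an embedded line in this tree. Indeed, the lifted pages on the two sides of a lifted annulus of $V_i\cap\bd N$ are different. It follows that each lifted page meets a boundary plane along at most one line. So the pages are essential, and \eqref{thick} gives the genus bound.

Suppose that no such $c$ exists. Put $C$ in minimal position with $\bd P$ at each end of $S\times[0,1]$. A system of essential arcs and non-peripheral closed curves in a page is determined up to isotopy by its intersection numbers with essential simple closed curves, boundary curves included \cite{FLP,Lu}. So the two traces of $C$ on each page are isotopic, once peripheral curves are ignored.

Join these traces across $P\times I$, and add $C\times[0,1]$. End each peripheral curve on the adjacent binding. We obtain a properly embedded surface in $E$. Let $F$ be a component.

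If $F$ is closed, it is a cycle of annuli which always crosses $S$ in the same direction. This puts $\Z^2$ in $\pi_1M$, which is impossible.

Otherwise $F$ is essential. Its universal cover is a tree of strips and bands, and minimal position makes this tree embed in the tree above. A boundary line which crosses the sutures runs along the entire line determined by its boundary plane. A boundary line parallel to the sutures occurs at the only vertex which the lift of $F$ shares with that line. Within one vertex, the lift of $F$ meets the plane in a connected set. So distinct boundary lines lie on distinct planes.

If $F$ has $j$ bands in $P\times I$, then $-\chi(F)=j$ and $|\bd F\cap s|=2j$. This contradicts \eqref{thick}.
\end{proof}

\begin{prop}\label{slices}
A tight contact structure which is extremal on $S$ contains disjoint basic slices, one parallel to each component of $S$.
\end{prop}

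\begin{proof}
Represent some components of $S$ by basic slices and the others by convex surfaces, all disjoint. Use as many basic slices as possible and, subject to that, as few rings as possible on the other components. Let $C$ consist of those rings, and suppose that it is nonempty.

Take $c$ from Lemma~\ref{imbalance}. If the end of $c\times I$ with the smaller intersection number lies on a basic slice, use Lemma~\ref{free} to shrink that slice so that its ring misses $c$.

Now Legendrian realize both ends efficiently. The only obstacle is that one end may separate off a subsurface free of dividing curves. In that case, first fold along a nonseparating curve in the subsurface.

The Imbalance Principle gives a bypass along the end with the larger intersection number. Lemma~\ref{bypass} then contradicts our choice.
\end{proof}

\subsection{The model}

Section~\ref{sec:class} will use a second closed manifold $M^\sharp$, obtained from the same $N$ by regluing the products $S_j\times[0,1]$ with other diffeomorphisms. Here $S_j$ denotes a component of $S$. We make the following choices once, for both $M$ and $M^\sharp$.

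For each component $F$ of $\bd N$, choose a one-holed torus in a page meeting $F$, and curves $\rho_F,\rho_F^*$ in this torus which meet once. We take these tori to be disjoint in $P$. We also require that, when $F$ and $F'$ are the ends of one product, the classes $\rho_F,\rho_F^*,\rho_{F'},\rho_{F'}^*$ be independent, for both gluings.

This can be arranged by choosing the tori for $\bd_+N$ first. Each page then still contains five disjoint one-holed tori, and a given plane in homology meets at most two of the five planes that they span.

Fix a basic slice along each $F$, on the outside of $N$, with ring $\rho_F$ on $F$ and ring $\rho_F^*$ on its far side. We call these the {\it end slices}. Finally, in each page $P_l$ choose a genus one subsurface $Z_l$ with two boundary components and connected complement, disjoint from the tori. Choose a nonseparating curve $c_l\subset Z_l$.

\begin{lemma}\label{vertical}
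A tight contact structure on $N$ with the single ring $\rho_F$ on each boundary component $F$ can be isotoped to be $I$-invariant near all the annuli $c_l\times I$. The horizontal annuli in these neighborhoods are convex and carry no dividing curves.
\end{lemma}

\begin{proof}
Fix a component $F$ of $\bd_-N$, write $\rho,\rho^*$ for its curves, and consider the pages whose bottoms lie on $F$. Legendrian realize $\rho^*$ on $F$ and the $c_l$ on $\bd_+N$. These curves will be kept fixed during all later realizations.

Inside invariant collars, fold both $F$ and $\bd_+N$ along a curve in each $Z_l$ parallel to one of its boundary components. On the folded surfaces $\bigcup\bd Z_l$ is nonisolating, and we realize it by nondegenerate closed leaves.

Form a surface $F_1$ from three kinds of pieces: the part of the folded $F$ outside the $Z_l$, the copies of the $Z_l$ in the folded $\bd_+N$, and the annuli $\bd Z_l\times I$. Smooth it, and perturb it within these annuli so that it is convex. Since $F_1$ is isotopic to $F$, it is extremal. Its rings are $\rho$ and some rings parallel to components of the $\bd Z_l$. The layer from $F$ to $F_1$ is invariant near $\rho^*$, and the region from $F_1$ to $\bd_+N$ is invariant near each $c_l$.

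Suppose that $F_1$ has a ring parallel to a component of $\bd Z_l$. Take a curve $\sigma$ such that:
\begin{itemize}
\item $\sigma$ meets $\rho$ once, running next to $\rho^*$, and misses $\rho^*$;
\item $\sigma$ meets each component of $\bd Z_l$ once;
\item $\sigma$ misses $c_l$ and the other subsurfaces $Z_{l'}$.
\end{itemize}
By the Imbalance Principle and (R2), the annulus over $\sigma$ contains a bypass along $F_1$ which straddles a ring other than $\rho$. Since $\sigma$ crosses each ring at most once, and also crosses $\rho$, the bypass is of Type A. It deletes that ring, and it stays away from $\rho^*\times I$ and from all the $c_l$.

Repeating this, we reach a surface $F_2$ whose only ring is $\rho$. The layer from $F$ to $F_2$ is still invariant near $\rho^*$, so it is $I$-invariant by Theorem~\ref{hkm}(d). All the layers above $F_2$ are invariant near the $c_l$. The constructions for different components $F$ are disjoint, and the lemma follows.
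\end{proof}

\begin{prop}\label{normal}
There is a contact structure $\xi_E$ on $E$, with dividing set $s$, with the following property. Let $\xi$ be tight and extremal, and suppose that it contains two disjoint basic slices in each product $S_j\times[0,1]$. Then $\xi$ is isotopic to an extension of $\xi_E$ by tight structures on the bindings.

The same holds on $M^\sharp$, with a model $\xi_E^\sharp$. In both cases, the structures on the bindings may be chosen using only the part of $\xi$ outside the regions between the two slices.
\end{prop}

\begin{proof}
{\it The products.} By Lemma~\ref{free}, the two given slices contain the required end slices. After an isotopy, $S_j\times[0,1]$ consists of the two end slices and a layer between them. Add the three relative Euler classes. By the independence of the four classes, the signs of $\rho_F$ and $\rho_{F'}$ in the sum are those given by the end slices. So Theorem~\ref{hkm}(a) determines $\xi$ on $S_j\times[0,1]$.

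{\it The annuli.} Apply Lemma~\ref{vertical} to $N$. Push a finger from one side of $c_l\subset\bd_-N$ across one dividing curve. Push a finger from the other side of $c_l\subset\bd_+N$ across one dividing curve. Choose the fingers once and for all, disjoint for different $l$, and Legendrian realize the resulting curves.

These two curves bound an annulus $A_l$, isotopic to $c_l\times I$, which is a graph in the invariant directions. It rises through the collar of $\bd_-N$ over the first finger, then through the neighborhood of $c_l\times I$, and then through the collar of $\bd_+N$ over the second finger. Thus $A_l$ is convex, and its dividing set consists of two $\bd$-parallel arcs, one for each finger.

Cutting along the $A_l$ is the convex form of a product annulus decomposition \cite{HKM2}. After edge-rounding, the dividing set consists of the boundaries of the rings and one closed curve on each copy of each $A_l$.

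{\it The disks.} Choose arcs in $P\setminus\bigcup c_l$, with endpoints on the $c_l$, which miss the curves $\rho_F$. Choose them to cut the pages into disks and annuli, with one annulus around each $\rho_F$ and one along each component of $\bd P$. The vertical disks over these arcs have $tb=-1$, so their dividing sets are unique.

Cutting along them leaves balls, the bindings with dividing set $s$, and one solid torus $U_F$ around each $\rho_F$. The torus $U_F$ has four longitudinal dividing curves. A meridian disk shows that it has at most two tight structures, whose relative Euler classes differ by $2[\rho_F]$.

{\it The signs.} It remains to see that only one choice on $U_F$ can occur. Extend the annulus $\rho_F^*\times I$ through the end slice along $F$. Its two boundary curves are nonseparating and miss the rings, so we may take them to be Legendrian with twisting zero. The annulus meets the core of $U_F$ once and misses the cores of all the other solid tori.

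Changing the structure on $U_F$ therefore changes the relative Euler number of this annulus by $2$, whatever is done on the other solid tori. By (R1), that number vanishes in every tight structure. Hence $\xi$ is determined outside the bindings. Nothing in the treatment of $N$ involved the layers between the given slices.
\end{proof}

Every basic slice contains two disjoint ones. So Propositions~\ref{slices} and~\ref{normal} prove Theorem~\ref{book}(1). For two extensions of the same model we have
\begin{equation}\label{euler}
e(\xi)-e(\xi')=2\sum_i(\kappa_i-\kappa_i')\,PD[\gamma_i].
\end{equation}

\section{Classification of extremal tight contact structures along a book}\label{sec:class}

We prove Theorem~\ref{book}(2), using the following results.

\begin{thm}\label{quoted}
\begin{enumerate}
\item[(a)] {\rm\cite{ET,Bo,KR}} Consider a cooriented foliation of a closed hyperbolic 3-manifold, with smooth leaves, continuous tangent planes, and a closed transversal through every point. It is a $C^0$-limit of contact structures. Those close enough to it are universally tight and weakly fillable.
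\item[(b)] {\rm\cite{EH}} Legendrian surgery preserves weak fillability.
\item[(c)] {\rm\cite[Theorem 4.2]{OS}} If $(Y,\xi)$ is weakly fillable, then the twisted contact invariant $c(\xi;\omega)$ is nonzero for some $\omega\in H^2(Y;\R)$.
\item[(d)] {\rm\cite{GV}, \cite[Theorem 2.1]{Si}} Let $\mathcal C$ be the cobordism of a Legendrian surgery from $(Y,\xi)$ to $(Y_1,\xi_1)$, and let $\Omega\in H^2(\mathcal C;\R)$. The map induced by a Spin$^c$ structure on $\mathcal C$ takes $c(\xi_1;\Omega)$ to $c(\xi;\Omega)$, up to a unit, if that structure is the canonical one. Otherwise it takes $c(\xi_1;\Omega)$ to zero.
\end{enumerate}
\end{thm}

\subsection{Regluing}

Let $N_i$ be the component of $N$ containing $V_i$. Since $\gamma_i$ is rationally nontrivial, there are classes $w_i\in H^1(N_i;\Z)$ whose values $a_i=w_i(\gamma_i)$ satisfy
$$a_i>\sum_{j<i}(p_j-1)a_j$$
and are positive. Adding classes dual to vertical annuli in the pages does not change $a_i$. So we may suppose that $w_i$ takes the value $1$ on some curve in each page. Then $w_i$ is primitive on every component of $\bd N_i$.

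The mapping class group is transitive on primitive classes. We can therefore reglue the products $S_j\times[0,1]$ so that the $w_i$ match. This defines $M^\sharp$, together with a class $w\in H^1(M^\sharp;\Z)$. The integer $\sum_i\kappa_ia_i$ determines all the $\kappa_i$.

Every mapping class of a closed surface is a product of right-handed twists about nonseparating curves. Hence there are links $L$ and $L'$ in $S\times(0,1)$, made of nonseparating curves on distinct levels, with the following property. Surgery on $L$, with coefficient $-1$ relative to the levels, turns $M$ into $M^\sharp$. The same surgery on $L'$ then turns $M^\sharp$ back into $M$.

\subsection{The foliations}

For each $X\subset\{1,\dots,m\}$ we construct a foliation $\mathcal F_X$ of $M$.

Foliate $V_i$ by a stack of saddles with $2p_i$ sides, tangent to $V_i\cap\bd N$ and transverse to $\bd P\times I$, as in \cite{Ga,Ya}. The core may be positively or negatively transverse to the stack. The two relative Euler numbers on a meridian disk differ by $2(p_i-1)$. Use the larger one exactly when $i\in X$.

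Extend over each page as a foliated $I$-bundle. This is possible because the page has positive genus and every orientation-preserving homeomorphism of $I$ is a commutator.

In $S_j\times[0,1]$, list the following curves from bottom to top: a filling family of nonseparating curves, the components of $L$ and $L'$, and another filling family. For each listed curve $b$, insert at its level a smooth foliated $I$-bundle in which $b$ has attracting holonomy on some leaf. Such a bundle is given by a homomorphism $\pi_1S_j\to\Z\to\operatorname{Diff}(I)$. This part of the foliation is independent of $X$.

To check tautness, form the directed graph whose vertices are the $S_j$ and whose edges are the pages. At each vertex, the Euler characteristics of the incoming pages and of the outgoing pages both sum to $\chi(S_j)$. So every edge lies on a directed cycle. Vertical arcs therefore close up to transversals, and points inside the bindings are reached by sliding along leaves.

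Let $\zeta_X$ be a contact structure very close to $\mathcal F_X$. It is extremal on $S$.

Near each listed curve $b$ there is a transverse annulus on which $\mathcal F_X$ enters along both boundary components. The characteristic foliation of $\zeta_X$ does the same and is nonsingular, so it has a closed leaf. This leaf is a Legendrian copy of $b$ with twisting zero.

Thus $L$ and $L'$ are Legendrian. By Lemma~\ref{filling}, each product contains a basic slice below them and another above them. Let $\zeta_X^\sharp$ on $M^\sharp$ be the result of Legendrian surgery on $L$, and let $\zeta_X'$ on $M$ be the result of further surgery on $L'$. Both are weakly fillable, hence tight, and both are extremal.

\subsection{Proof of Theorem~\ref{book}(2)}

The structures $\zeta_X$, $\zeta_X^\sharp$ and $\zeta'_X$ agree outside the regions between the slices. By Proposition~\ref{normal}, they are isotopic to extensions of the models by the {\it same} structures on the bindings. Let $\kappa_i(X)$ be the invariants of these structures. In particular, $\zeta'_X$ is isotopic to $\zeta_X$.

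We compute $w\smile e(\zeta_X^\sharp)$ in two ways. By \eqref{euler}, it equals $2\sum_i\kappa_i(X)a_i$ plus a constant.

On the other hand, outside the bindings, the plane fields $\zeta_X$ for different $X$ are homotopic through fields transverse to the vertical direction. The homotopy respects the tangent vectors of $L$, which are close to fixed directions in the leaves. Hence it survives the surgery. So $w\smile e(\zeta_X^\sharp)$ also equals $2\sum_{i\in X}(p_i-1)a_i$ plus a constant.

The sets $\emptyset$ and $\{1,\dots,m\}$ realize the entire possible range of the first expression, so the two constants agree. By the choice of the $a_i$, we conclude that $\kappa_i(X)=p_i-1$ for $i\in X$ and $\kappa_i(X)=0$ otherwise. Therefore $\zeta_X$ is isotopic to $\xi_X$. We have also shown that the Euler classes of the $\zeta_X^\sharp$ are distinct.

Now suppose that $\xi_X$ is isotopic to $\xi_Y$. Let $\mathcal C$ be the cobordism from $M^\sharp$ to $M$ given by $L'$. As a smooth cobordism it does not depend on $X$. Choose $\omega$ with $c(\zeta_X^\sharp;\omega)\ne0$. Since $\mathcal C$ has only 2-handles, $\omega$ extends to a class $\Omega$ on $\mathcal C$.

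By Theorem~\ref{quoted}(d), the canonical Spin$^c$ structure of the surgery on $\zeta_X^\sharp$ sends $c(\xi_X;\Omega)$ to a nonzero element. The same is then true of $c(\xi_Y;\Omega)$. So this Spin$^c$ structure is also canonical for the surgery on $\zeta_Y^\sharp$. Restricting to $M^\sharp$ gives $e(\zeta_X^\sharp)=e(\zeta_Y^\sharp)$, and hence $X=Y$. \qed

\section{Classification of tight contact structures on fibered hyperbolic 3-manifolds}\label{sec:fibered}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $W$ and $q$ from Lemma~\ref{walls}. Apply Proposition~\ref{deep} with $n\geq qK$, and with the $\ell$ that Lemma~\ref{area} assigns to the resulting set $\mathcal O$. Let $\Sigma_0$ be the cover corresponding to $G\cap\pi_1\Sigma$.

The group of $M'=M_{f'}$ is generated by $\pi_1\Sigma'\subset G$ and one further element. So its image in $\pi/G$ is cyclic, and Proposition~\ref{deep} applies. Let $W_j$ be the components of $W'$. Let $\xi_0$ be the perturbed fibration of $M'$, with Euler class $e_0$.

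We construct the bijection one rational homology class at a time. To a tight structure $\xi$ of defect $k\leq K$ assign the class
$$x=\tfrac12PD(e(\xi)-e_0)\in H_1(M';\Q),$$
and to an invariant $k$-point set $X$ assign $x=[X]$.

In either case each $x\cdot W_j$ is a nonnegative integer. For $X$ this is clear. For $\xi$, resolve the self-intersections of $W_j$ along the flow. This gives an embedded transverse surface, on which $e_0$ equals the Euler characteristic, and the inequality of Section~\ref{sec:convex} applies. Moreover,
$$\sum_j x\cdot W_j=qk\le n.$$
So $x\cdot W_j=0$ for all but at most $n$ components.

Fix such a class $x$. Let $S$ be the embedded transverse surface obtained by resolving, along the flow, the union of the $W_j$ with $x\cdot W_j=0$. Every tight structure of class $x$ is extremal on $S$, and so is $\xi_0$. Every invariant set of class $x$ suspends to orbits which miss $S$. By Proposition~\ref{deep}, the orbits missing $S$ are finitely many closed orbits $\gamma_1,\dots,\gamma_m$.

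If $m=0$, then $S$ is a cross-section, and its components are fibers. By \cite[Theorem 0.2]{HKM}, the only tight structure extremal on $S$ is $\xi_0$. The only invariant set missing $S$ is empty, so there is nothing more to prove.

Suppose that $m\ge1$. An orbit which misses $S$ in forward time lies in the stable leaf of some $\gamma_i$. Unless it equals $\gamma_i$, it meets $S$ in backward time. So each stable half-leaf of $\gamma_i$ meets $\bd_-N$ in a circle, and likewise each unstable half-leaf meets $\bd_+N$ in a circle.

The flow segments which start in thin annuli about the stable circles of $\gamma_i$ have as their closure a solid torus $V_i$ with core $\gamma_i$. On the rest of $N$, the flow defines a product $P\times I$. After parallel components of $S$ are discarded, $N$ is a book, and $p_i$ is the number of prongs of $\gamma_i$. The book is thick by Lemma~\ref{area}. Each $\gamma_i$ is rationally nontrivial because it meets the fiber positively. Hence Theorem~\ref{book} applies.

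Orient the $\gamma_i$ along the flow. By \eqref{euler}, an extension of $\xi_E$ has defect equal to that of $\xi_\emptyset$ plus $\sum_i\kappa_i|\gamma_i|$. One such extension is $\xi_0$, which has defect zero, and $\xi_\emptyset$ is tight, so its defect is nonnegative. It follows that $\xi_\emptyset$ has defect zero and is isotopic to $\xi_0$.

A tight structure of class $x$ is therefore an extension with $\sum_i\kappa_i|\gamma_i|=k$. This forces $\kappa_i=0$ whenever $|\gamma_i|>K$. The remaining orbits are nonsingular by hypothesis, so $p_i=2$ and $\kappa_i\in\{0,1\}$. The structure is thus $\xi_X$ for an invariant $k$-point set $X$, and $[X]=x$ by \eqref{euler}.

Conversely, every invariant set $X$ of class $x$ is a union of such nonsingular orbits $\gamma_i$. By Theorem~\ref{book}(2), the corresponding structures $\xi_X$ are pairwise non-isotopic perturbations of taut foliations, and by \eqref{euler} they have class $x$. This gives the bijection and statements (1) and (2).
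\end{proof}

\noindent{\it Remark.} If $f'$ has singular points of period at most $K$, the proof still shows that a tight structure of defect $k\le K$ differs from $\xi_0$ only in solid tori around closed orbits of total period at most $k$. We have not determined which of the modifications around a singular orbit are isotopic.

\begin{proof}[Proof of Corollary~\ref{virtual}]
By virtual fibering \cite{A2} and a further cyclic cover, we may start from $M_f$, where $f$ has a nonsingular fixed point. Let $\gamma\in\pi$ represent its orbit.

The group $\pi$ is conjugacy separable \cite{A2,HWZ}, and distinct closed orbits are not freely homotopic. So there is a finite index normal subgroup $G'\subset G$ such that, for $j\le K$, no power of a singular orbit with total period $j$ is conjugate to $\gamma^j$ modulo $G'$. The subgroup
$$\Pi_1=(G'\cap\pi_1\Sigma)\langle\gamma\rangle$$
defines a lift of $f$ with no singular point of period at most $K$. So does each finite index subgroup of $\Pi_1$ which contains $\gamma$.

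Choose $\delta\in G'\cap\pi_1\Sigma$ such that $\gamma$ and $\delta$ generate a free group of rank two. By separability, some finite index subgroup $\Pi\subset\Pi_1$ contains $\delta^i\gamma\delta^{-i}$ for $0\le i<n$, and contains none of $\delta,\dots,\delta^{n-1}$. The $n$ cosets $\Pi\delta^i$ are distinct and are fixed by $\gamma$. They give $n$ fixed points of the corresponding lift.
\end{proof}

\end{document}
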